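\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sieg}{\mathbb{H}_2}
\newcommand{\At}{\mathcal{A}_t}
\newcommand{\PSH}{\mathcal{P}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\covgen}{cov.gen}

\begin{document}

\title{The Covering Genus of Moduli Spaces of Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

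Complex abelian surfaces with a polarization of type $(1,t)$ are classified by a Siegel modular threefold $\At$. For a number of small values of $t$ the general such surface can be written down in terms of free parameters (see for example Gross and Popescu \cite{GP}). This stops as $t$ grows. Gritsenko \cite{Gri} found a canonical form on a smooth projective model of $\At$ for every $t\ge37$. Sankaran \cite{San} proved that $\mathcal A_p$ is of general type for primes $p\ge173$, and Erdenberger \cite{Erd} extended this to all $p>71$ and five smaller primes.

These theorems say that the general $(1,t)$--polarized surface does not move in a family over a rational curve. We ask how complicated the base of a family containing it has to be. This is measured by the \emph{covering genus} $\covgen(\At)$, the least geometric genus of a curve through a general point of $\At$. The same question for the moduli space of curves has recently been studied by Farkas \cite{Far}.

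We will determine the exact order of growth. There are constants $c,C>0$ such that
\begin{equation*}
 c\,t^2\le\covgen(\At)\le C\,t^2
\end{equation*}
for all sufficiently large $t$, prime or not. Moreover, all curves of genus less than $c\,t^2$ lie in one proper Zariski closed subset of $\At$. Since the volume of $\At$ has order $t^2$, the lower bound is linear in the volume. We prove it in this form for all Siegel modular threefolds of large volume which have no holomorphic $2$--forms.

Lower bounds for the genus of curves in Siegel modular varieties have so far come from negative curvature at a high full level. This goes back to Nadel \cite{Nad}; see also Hwang and To \cite{HT} and Brunebarbe \cite{Bru}. For principally polarized surfaces with level $n$ the bound in \cite{Bru} applies to all curves and has order $n$, while the volume has order $n^{10}$. Bounds linear in the volume are known for the gonality of modular curves (Abramovich \cite{Abr}) and for minimal submanifolds of small codimension in certain locally symmetric spaces (Fr\c{a}czyk and Lowe \cite{FL}). As in these two papers, a spectral gap will be essential. However, every $\At$ contains rational curves of bounded degree, for instance in the locus of products of elliptic curves. So we must also use that our curves move.

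Our main tool is a solution of the $\db$--equation for $(3,2)$--forms with a singular weight which is \emph{not} plurisubharmonic. Its curvature may be negative by an amount independent of the arithmetic group. With such a weight we turn a moving curve of small degree into a holomorphic $2$--form. On $\At$ there is no such form.

Section~\ref{sec:prelim} fixes the notation and explains the plan of the proof. In Section~\ref{sec:currents} we show that positive currents in the Hodge class cannot concentrate on small sets. This is used in Section~\ref{sec:weight} to construct the weight, and the $\db$--equation is solved in Section~\ref{sec:dbar}. Section~\ref{sec:degree} bounds the degree of a moving curve. The boundary and the fixed points, which matter when we pass from the degree to the genus, are treated in Section~\ref{sec:genus}. The main theorems follow in Section~\ref{sec:concl}.

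\section{Preliminaries}\label{sec:prelim}

We write the points of the Siegel upper half--plane $\sieg$ as $\tau=\left(\begin{smallmatrix}\tau_1&\tau_2\\ \tau_2&\tau_3\end{smallmatrix}\right)$ and put $G:=\Sp(4,\bbR)$. Throughout, $\Gamma\subset\Sp(4,\bbQ)$ is an arithmetic subgroup containing $-\mathbf 1$ and $X:=\Gamma\backslash\sieg$. Let $X^\circ\subset X$ be the locus over which $\Gamma/\{\pm\mathbf 1\}$ acts freely. The Satake compactification $X^*$ is normal and projective, and its boundary has dimension $1$. Let $L$ be the ample $\bbQ$--line bundle of modular forms of weight $1$. The degree of a curve in $X^*$ means its degree with respect to $L$. We put
\begin{equation*}
 v=v(\Gamma):=L^3,\qquad h=h(\Gamma):=\dim H^0(\sieg,\Omega^2)^\Gamma .
\end{equation*}
The space $\At$ is the quotient by the paramodular group
\begin{equation*}
 \Gamma_t:=\Sp(4,\bbQ)\cap
 \begin{pmatrix}
 \bbZ&\bbZ&\bbZ&t\bbZ\\
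 t\bbZ&\bbZ&t\bbZ&t\bbZ\\
 \bbZ&\bbZ&\bbZ&t\bbZ\\
 \bbZ&\frac1t\bbZ&\bbZ&\bbZ
 \end{pmatrix}.
\end{equation*}
Both invariants are known in this case. We include the short argument for the second.

\begin{Prop}\label{prop:para}
For every $t\ge1$ we have $v(\Gamma_t)=\frac{t^2}{1440}\prod_{p\mid t}(1+p^{-2})$ and $h(\Gamma_t)=0$.
\end{Prop}
\begin{proof}
The first formula follows from $v(\Gamma_1)=1/1440$ and the local volumes in \cite[Lemma~3.3.3]{RS}.

Let $\eta$ be an invariant holomorphic $2$--form. In the coordinates $\tau_1$, $z=\tau_2/t$, $w=\tau_3/t^2$ the group $\Gamma_t$ contains the full Jacobi group in its usual action, together with the translation $w\mapsto w+1/t$. Write
\begin{equation*}
 \eta\wedge d\tau_1=\sum_m\phi_m(\tau_1,z)\,e^{2\pi i\,mtw}\;d\tau_1\wedge dz\wedge dw .
\end{equation*}
Invariance and the Koecher principle show that $\phi_m$ is a holomorphic Jacobi form of weight $3-2=1$ and index $mt$ for $\SL(2,\bbZ)$. By a theorem of Skoruppa \cite[Theorem~5.7]{EZ} all such forms vanish. Hence $\eta\wedge d\tau_1=0$. The group $\Gamma_t$ also contains elements taking $\tau_1$ to $\tau_1+2n\tau_2+n^2\tau_3$ for every $n\in\bbZ$. The differentials of these functions span the cotangent space, so $\eta=0$.
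\end{proof}

From now on $c$ and $C$ denote positive \emph{absolute} constants, which may change from line to line. In particular they do not depend on $\Gamma$. Constants which may depend on all the data are denoted by $C'$.

Functions and forms on $X$ are understood as $\Gamma$--invariant objects on $\sieg$. Theorems about manifolds are applied to a finite Galois cover $X'=\Gamma'\backslash\sieg$ with $\Gamma'$ neat. We use the complete K\"ahler form $\omega:=-\ddb\log\det\im\tau$, the measure $dV:=\omega^3$, and the probability measure $\mu$ on $X$ proportional to $dV$. By \cite{Mum} we have $\int_X\omega^3=(2\pi)^3v$, and the integral of $\omega$ over a curve meeting $X$ is $2\pi$ times its degree.

Around any point $x$ we may identify $\sieg$ with the domain of symmetric $2\times2$ matrices $Z$ of operator norm $\|Z\|<1$, so that $x$ becomes $0$. Then $\omega=\ddb\rho$ with $\rho=-\log\det(\mathbf 1-Z\bar Z)$. The balls of the Kobayashi distance are
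\begin{equation*}
 B(x,r):=\{\|Z\|<\tanh(r/2)\}\subset\sieg ,
\end{equation*}
and $0\le\rho\le2r$ on $B(x,r)$. Balls are always taken in $\sieg$, so the injectivity radius of $X$ plays no role before Section~\ref{sec:genus}. We write $Y^{[r]}$ for the $r$--neighbourhood of $Y\subset X$. For an invariant function $f\ge0$ and an invariant measure $\nu\ge0$, unfolding gives
\begin{equation}\label{eq:unfold}
 \int_X f(x)\,\nu(B(x,r))\,dV(x)=\int_X\Bigl(\int_{B(y,r)}f\,dV\Bigr)\,d\nu(y).
\end{equation}
Finally, let $P_rf(x)$ be the mean of $f$ over the orbit of $\tanh(r/2)\mathbf 1$ under the stabilizer of $x$ in $G$.

\begin{Prop}\label{prop:gap}
\begin{enumerate}
\item On the functions of mean zero in $L^2(X,\mu)$ the operator $P_r$ has norm at most $C(1+r)^2e^{-r}$.
\item Every smooth compactly supported $(1,0)$--form $\gamma$ on $X$ satisfies $\|\gamma\|\le C\|\db\gamma\|$ in the $L^2$--norm.
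\end{enumerate}
\end{Prop}
\begin{proof}
Consider the subgroup $\SL(2,\bbR)\times\SL(2,\bbR)$ of $G$ acting on $\tau_1$ and $\tau_3$. Let $\Xi$ be the Harish-Chandra function of $\SL(2,\bbR)$. At hyperbolic distance $r$ it is at most $C(1+r)e^{-r/2}$. By the bound of Howe and Oh \cite[Theorem~1.1]{Oh}, in a unitary representation of $G$ without invariant vectors the matrix coefficients of $U(2)$--finite unit vectors are bounded on this subgroup by a multiple of $\Xi(g_1)\Xi(g_2)$. For $U(2)$--fixed vectors the multiple is $1$. Applied to the complement of the constants in $L^2(\Gamma\backslash G)$, this gives (1). By \cite{CHH} it also shows that this representation is tempered for each of the two factors.

For (2) let $f(g)$ be the coefficient of $d\tau_1$ in $g^*\gamma$ at the point $i\mathbf 1$. This function on $\Gamma\backslash G$ transforms by a nontrivial character of the centre of $U(2)$, so it has mean zero. The second factor fixes $\partial/\partial\tau_1$ along $\{\tau_2=0\}$. Hence $f$ is invariant under its rotation subgroup, and along each of its orbits $f$ is a function of $\tau_3$ whose $\bar\tau_3$--derivative is a coefficient of $g^*\db\gamma$. On the rotation invariant vectors of a tempered representation the hyperbolic Laplacian is at least $1/4$. Integration by parts therefore gives $\|f\|\le C\|\db\gamma\|$. By Schur orthogonality $\|f\|$ is a fixed multiple of $\|\gamma\|$.
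\end{proof}

We can now describe the proof. Suppose that $X^*$ is covered by curves $V_b$, where $b$ runs over a surface. Integration over the curves takes $\db$--closed $(3,1)$--forms to holomorphic $2$--forms in $b$ and kills the exact ones. Near a single curve $V$ it is easy to write down a closed form with nonzero integral. If the degree of $V$ is small compared with $v$, some modular form vanishes along $V$ to an order much larger than its weight. This gives a weight function with a pole along $V$ whose curvature is only slightly negative. If we can solve $\db$ for $(3,2)$--forms with such a weight, our local form extends to $X$, and then $h\ne0$.

The negative curvature has to be compensated, and we do so in two ways. Where the weight is nearly constant we use Proposition~\ref{prop:gap}(2). The remaining set is small. There we change the weight so that the sum of the two lowest eigenvalues of its curvature becomes positive, which is all that $(3,2)$--forms require.

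\section{Currents in the Hodge class}\label{sec:currents}

Let $\PSH$ be the set of $\Gamma$--invariant functions $\psi\not\equiv-\infty$ on $\sieg$ for which $\psi-\log\det\im\tau$ is plurisubharmonic. For $\psi\in\PSH$ the current $T_\psi:=\omega+\ddb\psi$ is positive. A modular form $F\neq0$ of weight $k>0$ defines the element
\begin{equation*}
 \psi_F:=\tfrac1k\log\|F\|^2,\qquad \|F\|^2:=(\det\im\tau)^k|F|^2 .
\end{equation*}
We fix forms $g_i$ of some weight $k$ which generate $kL$ on $X^*$ and put $\psi_*:=\frac1k\log\sum\|g_i\|^2$. On a normal space plurisubharmonic functions extend across analytic sets of codimension $2$ \cite{GR}. Hence every $\psi\in\PSH$ satisfies
\begin{equation}\label{eq:koecher}
 \psi\le\psi_*+C'.
\end{equation}
Since $\psi_*$ grows logarithmically on Siegel sets, the positive part $\psi_+$ is square integrable. We measure the local size of $\psi$ by
\begin{equation*}
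 E_R^\psi(x):=\int_{B(x,R)}|\psi|\,dV .
\end{equation*}
The point of the next lemma is that the exponent is larger than $1$.

\begin{Lem}\label{lem:moment}
Every $\psi\in\PSH$ is integrable. If $\int\psi\,d\mu=0$, then
\begin{equation*}
 \int_X(E_R^\psi)^{3/2}\,d\mu\le C\qquad\text{for }R\le10 .
\end{equation*}
\end{Lem}
\begin{proof}
We may take $R=10$. We first normalize $\psi$ by $\mu\{\psi\ge0\}\ge\frac12\ge\mu\{\psi>0\}$. Once the estimate is proved for this normalization, \eqref{eq:unfold} gives $\int|\psi|\,d\mu\le C$, and we can subtract the mean.

Put $u_s:=(\psi-s)_+$ for $s\ge0$. The mean value inequality for $\psi+\rho$ gives $\psi\le P_r\psi+2r$ and hence $u_{s+2r}\le P_ru_s$. As $u_s$ vanishes on half of $X$, its mean is at most $2^{-1/2}\|u_s\|$, with norms taken in $L^2(\mu)$. By Proposition~\ref{prop:gap}(1) there is an absolute $r_0$ such that $\|u_{s+2r_0}\|\le\frac45\|u_s\|$. Since $u_0\le u_{2r_0}+2r_0$, we obtain $\|u_0\|\le10r_0$ and therefore
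\begin{equation}\label{eq:tail}
 \|u_s\|\le Ce^{-cs}.
\end{equation}

Let $r\ge11$. The mean value inequality on unit balls shows that
\begin{equation*}
 \sup_{B(x,r+2)}\psi\le s+C+C\int_{B(x,r+3)}u_s\,dV .
\end{equation*}
By \eqref{eq:unfold} and \eqref{eq:tail} the last integral has mean at most $Ce^{Cr-cs}$ as a function of $x$. Taking for $s$ a large multiple of $r$, we find that outside a set of measure $Ce^{-2r}$ the point $x$ satisfies
\begin{enumerate}
\item[(a)] $\psi\le Cr$ on $B(x,r+2)$.
\end{enumerate}
Next apply Proposition~\ref{prop:gap}(1) and Chebyshev's inequality to the characteristic function of $\{\psi\ge0\}$. Its image under $P_r$ is positive outside a set of measure $Cr^4e^{-2r}$. Where it is positive,
\begin{enumerate}
\item[(b)] $\psi\ge0$ at some point at distance $r$ from $x$.
\end{enumerate}

Suppose that (a) and (b) hold. For a suitable constant the plurisubharmonic function $w:=\psi+\rho-Cr$ is negative on $B(x,r+2)$. The function $m(s):=\max_{\|Z\|\le e^s}w$ is convex. Let $s_0<s_1<s_2$ correspond to the radii $1$, $r$ and $r+1$. Then $m(s_1)\ge-Cr$ and $m(s_2)\le0$, while $(s_2-s_1)/(s_2-s_0)\ge ce^{-r}$. Convexity gives $m(s_0)\ge-Cre^r$. Applying the mean value inequality on the ball of radius $11$ around a point where $m(s_0)$ is attained, we get $E^\psi_{10}(x)\le Cre^r$.

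We have shown that $\mu\{E^\psi_{10}>Cre^r\}\le Cr^4e^{-2r}$ for all $r\ge11$, and the lemma follows.
\end{proof}

Let $\PSH_0$ be the convex set of those $\psi\in\PSH$ which have mean zero.

\begin{Cor}\label{cor:mass}
For $\psi\in\PSH_0$ and every Borel set $Y\subset X$ we have
\begin{equation*}
 \int_YT_\psi\wedge\omega^2+\int_Y|\psi|\,dV\le C\,v\,\mu(Y^{[1]})^{1/3}.
\end{equation*}
The set $\PSH_0$ is compact in $L^1(X)$.
\end{Cor}
\begin{proof}
Integration by parts against a cutoff function shows that the measure $\nu=T_\psi\wedge\omega^2+|\psi|\,dV$ satisfies $\nu(B(x,1))\le C(1+E_2^\psi(x))$. Apply \eqref{eq:unfold} to the characteristic function of $Y^{[1]}$, and then use H\"older's inequality and Lemma~\ref{lem:moment}.

A sequence in $\PSH_0$ is bounded in $L^1$, so a subsequence converges in $L^1_{\mathrm{loc}}$ to an element of $\PSH$. The inequality, applied to complements of large compact sets, shows that it converges in $L^1(X)$.
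\end{proof}

We normalize Lelong numbers so that $\log|z|^2$ has Lelong number $1$ at the origin. The next proof uses the balancing argument of Hersch and Li--Yau \cite{LY}, on which \cite{Abr} is also based.

\begin{Lem}\label{lem:div}
There is an absolute constant $\eps_0>0$ with the following property. The set $\mathcal W$ of prime divisors of $X$ along which some $\psi\in\PSH$ has Lelong number at least $1/\eps_0$ is countable.
\end{Lem}
\begin{proof}
The group $\Gamma$ has property (T) and hence finite abelianization. So a resolution of $X^*$ has no holomorphic $1$--forms, and its Picard group is countable. If $\mathcal W$ were uncountable, we could find distinct $W,W'\in\mathcal W$ meeting $X^\circ$ and a rational function $f$ with divisor $W-W'$ on $X$. Let $\psi\in\PSH$ have Lelong number at least $1/\eps_0$ along $W'$. By Siu's decomposition theorem
\begin{equation*}
 \psi+\eps_0^{-1}\log|a_0+a_1f|^2\in\PSH\qquad\text{for all }(a_0,a_1)\ne(0,0).
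\end{equation*}
If $g$ is a M\"obius transform of $f$, then $\eps_0^{-1}\log|g|^2$ is therefore a difference of two elements of $\PSH$. By Lemma~\ref{lem:moment}, $\log|g|^2$ is within $C\eps_0$ of a constant in $L^1(\mu)$.

The measure $f_*\mu$ on the unit sphere $\bbP^1\subset\bbR^3$ has no atoms. After a M\"obius transformation we may thus assume that the three coordinates $x_i$ of $f$ have mean zero. Each of them has the form $\tanh(\frac12\log|g|^2)$. So $x_i$ is within $C\eps_0$ of a constant in $L^1(\mu)$, and hence $\int|x_i|\,d\mu\le C\eps_0$. For small $\eps_0$ this contradicts $x_1^2+x_2^2+x_3^2=1$.
\end{proof}

\section{Construction of the weight}\label{sec:weight}

For a real $(1,1)$--form $T$ let $\sigma(T)$ be the sum of its two lowest eigenvalues with respect to $\omega$. This is a concave function of $T$. The inequality $\sigma(T)\ge s$ is equivalent to $2\,T\wedge\omega\ge s\,\omega^2$, and we use this as its definition when $T$ is a current.

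We will make $\sigma(T_\psi)$ large on a given small set. Following Demailly \cite{Dem93}, we use Yau's theorem to concentrate the Monge--Amp\`ere mass there. The product of the three eigenvalues is then large, and Corollary~\ref{cor:mass} prevents the top eigenvalue from being responsible for this.

\begin{Lem}\label{lem:yau}
For every $A>0$ there is an $\eta>0$, independent of $\Gamma$, with the following property. If $a:X\to[0,1]$ is continuous and $\mu(\{a>0\}^{[3]})\le\eta$, then some $\psi\in\PSH_0$ satisfies $\sigma(T_\psi)\ge Aa$.
\end{Lem}
\begin{proof}
We need one $\psi\in\PSH_0$ such that
\begin{equation}\label{eq:test}
 2\int_XT_\psi\wedge\omega\wedge S\ge A\int_Xa\,S\wedge\omega^2
\end{equation}
for all continuous compactly supported $(1,1)$--forms $S\ge0$. Both sides are linear in $S$, and they are affine and continuous in $\psi$. As $\PSH_0$ is compact and convex, the minimax theorem allows us to choose $\psi$ depending on $S$.

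Since $aS\le S$, it suffices to treat the following situation. The form $S$ is supported in the closure of $\{a>0\}$, we have $S\wedge\omega^2=q\,dV$ with $\int_Xq\,dV=1$, and we want the left hand side of \eqref{eq:test} to be at least $A$.

Choose a projective resolution of the Satake compactification of $X'$ which is an isomorphism over $X'$, and a K\"ahler form $\kappa$ on it. The form $\theta:=T_{\psi_*}$ extends to a smooth semipositive form, and $\int\theta^3=(2\pi)^3vd$, where $d$ is the degree of $X'\to X$. The measure $vq\,dV$ on $X'$ has the smaller mass $vd$. By Yau's theorem \cite{Yau} there is for each $j\ge1$ a K\"ahler form $T_j$ in the class of $\theta+\kappa/j$ with $T_j^3\ge vq\,dV$. The product of the eigenvalues of $T_j$ is at most $\sigma(T_j)^2\tr T_j$, so
\begin{equation*}
 q\le v^{-1}\sigma(T_j)^2\tr T_j .
\end{equation*}
Let $\chi:X\to[0,1]$ be continuous, equal to $1$ on the support of $S$, and compactly supported in $\{a>0\}^{[2]}$. Then $q\le(v^{-1}\chi\tr T_j)^{1/3}(\sigma(T_j)q)^{2/3}$, and H\"older's inequality yields
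\begin{equation*}
 1\le C\Bigl(\frac1{vd}\int_{X'}\chi\,T_j\wedge\omega^2\Bigr)
 \Bigl(\frac1d\int_{X'}T_j\wedge\omega\wedge S\Bigr)^2 .
\end{equation*}
Both integrals are linear in $T_j$ and have $\Gamma$--invariant test forms. So the inequality persists if we pass to a weak limit of the $T_j$ and average over $\Gamma/\Gamma'$. The resulting current is $T_\psi$ for some $\psi\in\PSH_0$. By Corollary~\ref{cor:mass} the first factor is now at most $C\eta^{1/3}$. Hence $\int_XT_\psi\wedge\omega\wedge S\ge c\,\eta^{-1/6}$, which is enough if $\eta$ is small.
\end{proof}

The function given by the lemma may itself be large on a new set, where we will again need positivity. A fixed point argument resolves this.

\begin{Prop}\label{prop:fixed}
For every $A>0$ there is an $N\ge2$, independent of $\Gamma$, with the following property. For each $\psi'\in\PSH_0$ there is a $\psi''\in\PSH_0$ such that $\psi:=\frac12(\psi'+\psi'')$ satisfies
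\begin{equation*}
 \sigma(T_\psi)\ge A\quad\text{on the open set }\{E_4^\psi>N\}.
\end{equation*}
\end{Prop}
\begin{proof}
For $u\in\PSH_0$ put $\bar u:=\frac12(\psi'+u)$ and $a_u:=\min\{1,(E_4^{\bar u}-N+1)_+\}$. The set $\{a_u>0\}^{[3]}$ is contained in $\{E_7^{\bar u}>N-1\}$, which has measure at most $C(N-1)^{-3/2}$ by Lemma~\ref{lem:moment}. If $N$ is large in terms of $A$, Lemma~\ref{lem:yau} shows that the convex set
\begin{equation*}
 \Phi(u):=\{u'\in\PSH_0\,;\ \sigma(T_{u'})\ge2A\,a_u\}
\end{equation*}
is nonempty. Convergence of $u$ in $L^1$ implies locally uniform convergence of $a_u$, so $\Phi$ has closed graph. By the Kakutani--Fan--Glicksberg theorem there is a $\psi''\in\Phi(\psi'')$. Since $T_\psi\ge\frac12T_{\psi''}$, it has the required property.
\end{proof}

\section{Solution of the $\db$--equation}\label{sec:dbar}

We write $\|\alpha\|_\varphi^2:=\int_X|\alpha|^2e^{-\varphi}dV$ and denote the corresponding Hilbert space by $L^2(\varphi)$. We first show that Proposition~\ref{prop:gap}(2) survives on the set where the weight is small. Our weights have poles, so smallness can only be required in an integral sense.

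\begin{Lem}\label{lem:wgap}
For every $C_0$ there is a $C_1$, independent of $\Gamma$, with the following property. Let $K\subset X$ be closed and let $\varphi$ be a smooth function on $X$ with $\int_{B(y,3)}e^{10|\varphi|}dV\le C_0$ for all $y\in K$. Then every smooth compactly supported $(1,0)$--form $\gamma$ satisfies
\begin{equation*}
 \|\gamma\|_\varphi^2\le C_1\Bigl(\|\db\gamma\|_\varphi^2+\int_{X\setminus K}|\gamma|^2e^{-\varphi}dV\Bigr).
\end{equation*}
\end{Lem}
\begin{proof}
For a form $\alpha$ put $[\alpha]_p^2:=\int_X\|\alpha\|^2_{L^p(B(x,1))}\,dV(x)$. By Minkowski's inequality and \eqref{eq:unfold}, any other fixed radius gives an equivalent norm, with absolute constants. Also $[\alpha]_2$ is a fixed multiple of $\|\alpha\|$. Let $p=20/11$ and $q=20/9$. We claim that
\begin{equation}\label{eq:pq}
 [\gamma]_q\le C\,[\db\gamma]_p .
\end{equation}

Let $\square$ be the $\db$--Laplacian of $\sieg$. Choose an even Schwartz function $f$ with $f(0)=1$ and compactly supported Fourier transform. By finite propagation speed \cite{CGT}, the operator $Q:=f(\sqrt\square)$ has a smooth $G$--invariant kernel supported at bounded distance from the diagonal. It commutes with $\db$. On $(1,0)$--forms we have
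\begin{equation*}
 1-Q^2=R\,\db,\qquad R:=g(\sqrt\square)\,\db^*,\quad g(s):=\bigl(1-f(s)^2\bigr)/s^2 .
\end{equation*}
Here $R$ is a $G$--invariant pseudodifferential operator of order $-1$, again with kernel supported at bounded distance from the diagonal. As $\frac1p-\frac1q<\frac16$, it maps $L^p$ to $L^q$ locally, and so $[R\db\gamma]_q\le C[\db\gamma]_p$. Moreover, Proposition~\ref{prop:gap}(2) gives
\begin{equation*}
 [Q^2\gamma]_q\le C\|Q\gamma\|\le C\|Q\db\gamma\|\le C[\db\gamma]_p .
\end{equation*}
This proves \eqref{eq:pq}.

Suppose that $\gamma$ is supported in $K^{[1]}$. On every unit ball meeting its support, $e^{\pm\varphi/2}$ has $L^{20}$--norm at most $C_0^{1/20}$. Since $\frac1q+\frac1{20}=\frac12=\frac1p-\frac1{20}$, H\"older's inequality and \eqref{eq:pq} give $\|\gamma\|_\varphi\le C\,C_0^{1/10}\|\db\gamma\|_\varphi$. For general $\gamma$ we apply this to $\chi\gamma$, where $\chi:X\to[0,1]$ is smooth, equals $1$ near $K$, is supported in $K^{[1]}$ and satisfies $|d\chi|\le C$.
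\end{proof}

\begin{Thm}\label{thm:dbar}
There is an absolute constant $\eps\in(0,\eps_0]$ such that for every $\psi_0\in\PSH$ there is a $\psi\in\PSH$ with the following properties.
\begin{enumerate}
\item $\psi\le\frac14(\psi_0-\psi_*)+C'$. In particular $\psi$ is bounded above.
\item Every $\db$--closed $(3,2)$--form in $L^2(\eps\psi)$ equals $\db u$ for some $(3,1)$--form $u\in L^2(\eps\psi)$.
\end{enumerate}
\end{Thm}
\begin{proof}
\emph{Choice of the constants and of $\psi$.} Consider the functions $u$ on $B(y,4)$ for which $u+\rho$ is plurisubharmonic and $\int|u|\,dV\le1$. By the mean value inequality and \cite[Theorem~4.4.5]{Hor} there are absolute constants $c_2,C_2$ such that
\begin{equation}\label{eq:hor}
 u\le C_2\ \text{ on the closure of }B(y,3),\qquad\int_{B(y,3)}e^{-c_2u}dV\le C_2 .
\end{equation}
Hence there is an absolute $C_0$ such that $\int_{B(y,3)}e^{c_2|u'|}dV\le C_0$ whenever $u\le u'\le C_2+1$ on $B(y,3)$. Let $C_1$ be given by Lemma~\ref{lem:wgap}, put $A:=3C_1$, let $N$ be given by Proposition~\ref{prop:fixed}, and put
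\begin{equation*}
 \eps:=\min\{\eps_0,\ 1/A,\ c_2/(10N)\}.
\end{equation*}

Choose any cusp form $F\ne0$ for $\Gamma$. Let $\psi'\in\PSH_0$ differ from $\frac12(\psi_0+\psi_F)$ by a constant, and let $\psi=\frac12(\psi'+\psi'')$ be as in Proposition~\ref{prop:fixed}. Applying \eqref{eq:koecher} to $\psi''$ we get
\begin{equation*}
 \psi\le\tfrac14(\psi_0-\psi_*)+\tfrac14(\psi_F+3\psi_*)+C'.
\end{equation*}
Products of a positive power of $F$ with powers of the $g_i$ are cusp forms, so $\psi_F+3\psi_*$ tends to $-\infty$ at the boundary. This proves (1). It also shows that $\psi$ tends to $-\infty$ at the boundary. In particular the set $K:=\{E^\psi_4\le N\}$ is compact. We have $\sigma(T_\psi)\ge A$ on $X\setminus K$, and \eqref{eq:hor} holds for $u=\psi/N$ and $y\in K$.

\emph{Smoothing.} There are smooth functions $\psi_j$ on $X$, each constant outside a compact set, such that with $T_j:=\omega+\ddb\psi_j$ the following holds.
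\begin{enumerate}
\item[(a)] $\psi\le\psi_j\le C'$ uniformly in $j$, and $\psi_j\to\psi$ almost everywhere. On $K^{[3]}$ we have $\psi_j\le(C_2+1)N$.
\item[(b)] $T_j\ge-\omega$, and $e_j:=\bigl(A\,1_{X\setminus K}-\sigma(T_j)\bigr)_+$ tends to $0$ almost everywhere.
\end{enumerate}
Indeed, by \cite[Th\'eor\`eme~9.1]{Dem82} a bounded $\omega$--plurisubharmonic function $u$ on a K\"ahler manifold is the decreasing limit of smooth functions $u_\nu$ with $\omega+\ddb u_\nu\ge\theta_\nu-\lambda_\nu\omega$. Here $\lambda_\nu\to0$ locally uniformly, and the forms $\theta_\nu\ge0$ converge almost everywhere to the absolutely continuous part of $\omega+\ddb u$. We apply this on $X'$ to $u=\max(\psi,-l)$. This function equals $-l$ outside a compact set. Almost everywhere on $\{\psi>-l\}$ the absolutely continuous part of $\omega+\ddb u$ dominates that of $T_\psi$. On a large relatively compact open set we take a regularized maximum of $u_\nu$ and $1-l$. For large $\nu$ it is constant near the boundary of this set, and we extend it by that constant. Then we average over $\Gamma/\Gamma'$, which is harmless because $\sigma$ is concave. Letting first $\nu$ and then $l$ tend to infinity, we obtain the $\psi_j$ as a diagonal sequence.

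\emph{The estimate for smooth weights.} Put $\varphi_j:=\eps\psi_j$ and $\varphi:=\eps\psi$. A $(3,2)$--form can be written as $\alpha=\gamma\wedge\omega^2/2$, where $\gamma$ is a $(1,0)$--form with $|\gamma|=|\alpha|$. For smooth $\alpha$ with compact support the Bochner--Kodaira formula, in the version of \cite{Ber}, gives
\begin{equation*}
 \|\db\alpha\|^2_{\varphi_j}+\|\db^*\alpha\|^2_{\varphi_j}\ge\|\db\gamma\|^2_{\varphi_j}+\eps\int_X(\sigma(T_j)-2)\,|\alpha|^2e^{-\varphi_j}dV ,
\end{equation*}
the adjoint being taken in $L^2(\varphi_j)$. By (a) and the choice of $\eps$, Lemma~\ref{lem:wgap} applies to $\varphi_j$. Since $A\eps\le1$ it yields
\begin{equation*}
 \|\db\gamma\|^2_{\varphi_j}\ge A\eps\,\|\db\gamma\|^2_{\varphi_j}\ge3\eps\,\|\alpha\|^2_{\varphi_j}-A\eps\int_{X\setminus K}|\alpha|^2e^{-\varphi_j}dV .
\end{equation*}
Combining the two inequalities we find
\begin{equation}\label{eq:apriori}
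 \|\alpha\|^2_{\varphi_j}\le\eps^{-1}\bigl(\|\db\alpha\|^2_{\varphi_j}+\|\db^*\alpha\|^2_{\varphi_j}\bigr)+\|\sqrt{e_j}\,\alpha\|^2_{\varphi_j}.
\end{equation}
The metric is complete and $0\le e_j\le A+2$. So \eqref{eq:apriori} extends to all $\alpha$ in the domains of $\db$ and $\db^*$.

Let $\beta\in L^2(\varphi)$ be a closed $(3,2)$--form, and let $\pi_j$ be the orthogonal projection of $L^2(\varphi_j)$ onto $\ker\db$. For $\alpha$ in the domain of $\db^*$ we have $\langle\beta,\alpha\rangle_{\varphi_j}=\langle\beta,\pi_j\alpha\rangle_{\varphi_j}$ and $\db^*\pi_j\alpha=\db^*\alpha$. We apply \eqref{eq:apriori} to $\pi_j\alpha$. The Hahn--Banach theorem then provides forms $u_j$ and $r_j$ with
\begin{equation}\label{eq:approx}
 \beta=\db u_j+\pi_j(\sqrt{e_j}\,r_j),\qquad
 \eps\|u_j\|^2_{\varphi_j}+\|r_j\|^2_{\varphi_j}\le\|\beta\|^2_\varphi .
\end{equation}

\emph{Passage to the limit.} Inside the unweighted $L^2$--space of $(3,2)$--forms consider the closed subspaces
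\begin{equation*}
 H_j:=e^{-\varphi_j/2}\bigl(\ker\db\cap L^2(\varphi_j)\bigr),\qquad
 H:=e^{-\varphi/2}\bigl(\ker\db\cap L^2(\varphi)\bigr).
\end{equation*}
By (a) and dominated convergence, every element of $H$ is a strong limit of elements of $H_j$. The functions $e^{\varphi_j/2}$ are uniformly bounded and converge almost everywhere, so every weak limit point of a bounded sequence of elements of $H_j$ lies in $H$. These two facts imply that the orthogonal projections $\Pi_j$ onto $H_j$ converge strongly to the projection onto $H$. Together with (b) this gives $\sqrt{e_j}\,\Pi_j\xi\to0$ strongly for every $\xi\in L^2$. Hence
\begin{equation*}
 e^{-\varphi_j/2}\pi_j(\sqrt{e_j}\,r_j)=\Pi_j\bigl(\sqrt{e_j}\,e^{-\varphi_j/2}r_j\bigr)
\end{equation*}
tends weakly to zero, and so does the error term in \eqref{eq:approx}. A subsequence of $e^{-\varphi_j/2}u_j$ converges weakly to $e^{-\varphi/2}u$ for some $u\in L^2(\varphi)$. Along it $u_j\to u$ weakly, and we conclude that $\db u=\beta$.
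\end{proof}

\section{The degree of a moving curve}\label{sec:degree}

By a \emph{covering family} we mean a smooth projective threefold $U$ with surjective morphisms $f:U\to X^*$ and $\pi:U\to B$, where $B$ is a smooth surface, such that the general fibre $V_b$ of $\pi$ is an irreducible curve mapped birationally onto its image by $f$. The degree of the family is $f^*L\cdot V_b$. Any algebraic family of irreducible curves whose union is dense gives rise to a covering family, by cutting down the base and resolving. The integration over the $V_b$ used below is the transform of Andreotti and Norguet \cite{AN}.

\begin{Thm}\label{thm:degree}
There is an absolute constant $c>0$ such that every covering family of curves on $X^*$ has degree at least $c\,v/(1+h)$.
\end{Thm}
\begin{proof}
Let $\delta$ be the degree of the family. Let $m$ be the least positive integer with $m(m+1)/2>h$ and put $M:=4(m+1)/\eps$. Since $M^2\le C(1+h)$, it suffices to derive a contradiction from the assumption $3M^2\delta<v$.

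\emph{The weight.} Let $V=V_0$ be a very general fibre. By Lemma~\ref{lem:div} we may assume that $f(V)$ is not contained in the closure of any member of $\mathcal W$. Let $b=(b_1,b_2)$ be coordinates on a small ball $\Delta\subset B$ around $0$ over which $\pi$ is smooth. Let $U^\circ\subset\pi^{-1}(\Delta)$ be the locus where $f$ is a local isomorphism to $X^\circ$. We may assume that it contains all but finitely many points of each fibre.

The normal bundle of $V$ in $U$ is trivial. So for large and divisible $k$, vanishing to order at least $kM$ along $V$ imposes at most
\begin{equation*}
 \sum_{0\le j<kM}(j+1)(k\delta+1)=\tfrac12M^2\delta\,k^3+O(k^2)
\end{equation*}
conditions on the pullback of a modular form of weight $k$. These forms make up a space of dimension $\frac16vk^3+O(k^2)$. Hence a nonzero form $s$ satisfies all the conditions, and then $\psi_s-\psi_*\le M\log|b|^2+C'$ on $U^\circ$. Let $\psi$ be given by Theorem~\ref{thm:dbar} for $\psi_0=\psi_s$, and put $\varphi:=\eps\psi$. We obtain
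\begin{equation}\label{eq:pole}
 e^{\varphi\circ f}\le C'\,|b|^{2m+2}\qquad\text{on }U^\circ .
\end{equation}

By the theorems of Siu and Skoda, the set $\Sigma$ where $\psi$ has Lelong number at least $1/\eps$ is analytic, and $e^{-\varphi}$ is locally integrable outside $\Sigma$. The boundary of $X^*$ has dimension $1$, so by the theorems of Remmert--Stein and Chow the two--dimensional components of $\Sigma$ are algebraic. They belong to $\mathcal W$ and thus do not contain $f(V)\cap X$. We can therefore choose a point of $V\cap U^\circ$ whose image $x$ has no other preimage in $V$, and such that near $x$ the set $\Sigma$ is contained in $f(V)$. We complete $b$ to coordinates $(z,b_1,b_2)$ at this point and use $f$ to regard them as coordinates on a small neighbourhood of $x$. In this chart $\Sigma\subset\{b=0\}$.

\emph{The closed form.} Choose smooth bump functions $\chi_1(z)\ge0$ and $\chi_2(b)$ of small support, both equal to $1$ near $0$. For a polynomial $P(b)$ of degree less than $m$ we define a smooth $(3,1)$--form on $X$, supported in our chart, by
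\begin{equation*}
 \alpha_P:=P(b)\,\chi_1(z)\,\chi_2(b)\;d\bar z\wedge dz\wedge db_1\wedge db_2 .
\end{equation*}
Only the derivative of $\chi_2$ contributes to $\db\alpha_P$. So the support of $\db\alpha_P$ does not meet $\Sigma$, and $\db\alpha_P\in L^2(\varphi)$. By Theorem~\ref{thm:dbar} there is a $u_P\in L^2(\varphi)$, which we may choose to be linear in $P$, with $\db u_P=\db\alpha_P$. As $\varphi$ is bounded above, $\alpha_P-u_P$ is a closed form in the unweighted $L^2$--space.

Every harmonic $L^2$--form of type $(3,1)$ is the product of $\omega$ with a holomorphic $2$--form, so these forms span a space of dimension at most $h$. The polynomials $P$ form a space of dimension $m(m+1)/2>h$. We can thus fix $P\ne0$ such that the harmonic part of $\alpha_P-u_P$ vanishes. Since $X$ is complete, $\alpha_P-u_P$ is then an $L^2$--limit of forms $\db\zeta$, where $\zeta$ is a smooth $(3,0)$--form with compact support.

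\emph{Integration over the curves.} For a $(3,1)$--form $\alpha$ on $X$ and a bounded measurable function $w$ on $\Delta$ put
\begin{equation*}
 I(\alpha,w):=\int_{U^\circ}f^*\alpha\wedge\pi^*(w\,d\bar b_1\wedge d\bar b_2).
\end{equation*}
We give $U^\circ$ the metric $f^*\omega$. The measure $|db_1\wedge db_2|^2dV$ is a constant multiple of $db_1\wedge db_2\wedge d\bar b_1\wedge d\bar b_2\wedge f^*\omega$, and $f^*\omega$ has integral $2\pi\delta$ over each fibre. A point of $X$ has at most $\deg f$ preimages in $U^\circ$. So the Cauchy--Schwarz inequality and \eqref{eq:pole} give
\begin{equation}\label{eq:cs}
 |I(\alpha,w)|^2\le C'\|\alpha\|^2\int_\Delta|w|^2,\qquad
 |I(\alpha,w)|^2\le C'\|\alpha\|_\varphi^2\int_\Delta|w|^2|b|^{2m+2},
\end{equation}
where we integrate with respect to Lebesgue measure on $\Delta$.

We claim that $I(\db\zeta,w)=0$ for $\zeta$ as above. Write $f^*\zeta=\xi\wedge db_1\wedge db_2$ with a relative $(1,0)$--form $\xi$. By Fubini's theorem, for almost every $b$ the restriction $\xi_b$ of $\xi$ to $V_b\cap U^\circ$ is square integrable and $d\xi_b$ is integrable. The finitely many punctures of this curve can be cut off by functions whose differentials tend to $0$ in $L^2$. Hence Stokes' theorem gives $\int d\xi_b=0$, which proves the claim. By the first inequality in \eqref{eq:cs} it follows that
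\begin{equation*}
 I(\alpha_P,w)=I(u_P,w).
\end{equation*}

Let $w$ be supported in a sufficiently small ball $\Delta'$ around $0$. By the choice of $x$, only the branch of $V_b$ in our chart contributes to $I(\alpha_P,w)$. So $I(\alpha_P,w)$ is a fixed nonzero multiple of $\int Pw$. The second inequality in \eqref{eq:cs}, applied to $u_P$, now shows that
\begin{equation*}
 \Bigl|\int_{\Delta'}Pw\Bigr|^2\le C'\int_{\Delta'}|w|^2|b|^{2m+2}
\end{equation*}
for all such $w$. This means that $\int_{\Delta'}|P|^2|b|^{-2m-2}$ is finite. For a nonzero polynomial of degree less than $m$ in two complex variables this integral diverges, and we have reached a contradiction.
\end{proof}

\section{The boundary and the fixed points}\label{sec:genus}

A curve of large degree can still have small genus if it passes very often through $X^*\setminus X^\circ$. As in \cite{Nad}, we exclude this by means of modular forms which vanish there to high order. To find them we do not need a description of the cusps or the singularities. We only use that most of $X$ has large injectivity radius when $v$ is large.

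\begin{Prop}\label{prop:genus}
There is an absolute constant $v_0$ with the following property. If $v\ge v_0$, then there is a proper Zariski closed subset of $X^*$ such that every irreducible curve not contained in it, of degree $\delta$ and geometric genus $g$, satisfies $\delta\le4g-4$.
\end{Prop}
\begin{proof}
It suffices to prove the assertion for almost all members of any sequence of groups with $v\to\infty$. The symbol $o(1)$ refers to such a sequence.

On the Satake compactification of $X'$, $L$ is a line bundle. An element of $\Gamma$ fixing a point acts on the fibre by a root of unity which is an eigenvalue of its action on $\bigwedge^2\bbQ^4$. Such roots of unity have bounded order. So there is an absolute $n$ for which $nL$ is Cartier on $X^*$.

Let $F_1,F_2,\dots$ be an orthonormal basis of the cusp forms of weight $6$. For a set $I$ of four indices consider the Jacobian
\begin{equation*}
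 J_I:=\det\bigl(F_i,\ \partial F_i/\partial\tau_1,\ \partial F_i/\partial\tau_2,\ \partial F_i/\partial\tau_3\bigr)_{i\in I}.
\end{equation*}
It is a cusp form of weight $27$. Where $J_I\ne0$, the four forms define a local isomorphism from $\sieg$ to $\bbP^3$ which factors through $X$. Hence all $J_I$ vanish on $X^*\setminus X^\circ$.

The kernel $\sum F_i(\tau)\overline{F_i(\tau')}$ is, up to a constant, the Poincar\'e series over $\Gamma/\{\pm\mathbf 1\}$ of the integrable kernel $\det((\tau-\bar\tau')/2i)^{-6}$ (see \cite[\S6]{Kli}). Suppose that $B(x,R)$ embeds in $X$. By the mean value inequality on disjoint unit balls, the terms other than the first are bounded on $B(x,1)\times B(x,1)$ by a tail of the integral of the absolute value of this kernel. So their sum and its derivatives tend to $0$ as $R\to\infty$, uniformly in $\Gamma$ and $x$. By the Cauchy--Binet formula, $\sum_I|J_I|^2$ is the determinant of the $4\times4$ matrix of $1$--jets of the kernel on the diagonal. For the first term alone this determinant, multiplied by $(\det\im\tau)^{27}$, is positive and $G$--invariant, hence constant. It follows that
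\begin{equation*}
 \theta:=\ddb\log\sum\nolimits_I|J_I|^2
\end{equation*}
is arbitrarily close to $27\omega$ at $x$ once $R$ is large. By \cite[Theorem~1.5]{ABB}, for each fixed $R$ the points $x$ for which $B(x,R)$ embeds have $\mu$--measure $1-o(1)$.

Let $\wt X\to X^*$ be a resolution on which the monomials of degree $n$ in the $J_I$ span a linear system with fixed divisor $E$ and free moving part. The class $\alpha:=27L-E/n$ is nef and is represented by the semipositive form $\theta/2\pi$. Putting $\beta:=27L$, we have shown that
\begin{equation*}
 (1-o(1))\,\beta^3\le\alpha^3\le\alpha^2\beta\le\beta^3 .
\end{equation*}
Let $s$ be the largest number such that $\alpha-s\beta$ is pseudoeffective. The Diskant inequality \cite[Theorem~F]{BFJ} for nef and big classes states that
\begin{equation*}
 \bigl((\alpha^2\beta)^{1/2}-s\,(\beta^3)^{1/2}\bigr)^3\le(\alpha^2\beta)^{3/2}-\alpha^3\,(\beta^3)^{1/2}.
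\end{equation*}
Hence $s\ge1-o(1)$. So $\frac12L-E$ is eventually big, and thus $\bbQ$--linearly equivalent to an effective $\bbQ$--divisor $D$.

Consider a curve which is not contained in the image of $D$, of $E$ or of the exceptional locus. Its normalization $V$ maps to $\wt X$, and $E\cdot V\le\delta/2$. The set $S\subset V$ of points which are not mapped to $X^\circ$ lies over $E$, so it has at most $\delta/2$ elements. The universal cover of $V\setminus S$ has a nonconstant holomorphic map to $\sieg$. By the Schwarz lemma the pullback of $\omega$ is bounded by the hyperbolic area form. Integrating, we obtain
\begin{equation*}
 \delta\le2g-2+|S|\le2g-2+\delta/2 .\qedhere
\end{equation*}
\end{proof}

\section{Conclusions}\label{sec:concl}

We first combine the last two sections for an arbitrary group.

\begin{Thm}\label{thm:general}
There are absolute constants $c,v_0>0$ with the following property. Let $\Gamma\subset\Sp(4,\bbQ)$ be an arithmetic subgroup with $v(\Gamma)\ge v_0$. Then there is a proper Zariski closed subset of $X^*$ which contains every irreducible curve of geometric genus less than
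\begin{equation*}
 c\,\frac{v(\Gamma)}{1+h(\Gamma)} .
\end{equation*}
\end{Thm}
\begin{proof}
As $L$ is ample, the irreducible curves whose degree is below the bound of Theorem~\ref{thm:degree} form finitely many algebraic families. By that theorem none of them covers $X^*$. Let $Y$ be the union of the closure of all these curves with the subset given by Proposition~\ref{prop:genus}. A curve not contained in $Y$ satisfies $4g>\delta\ge c\,v/(1+h)$.
\end{proof}

For the paramodular groups this bound has the correct order, which is our main result.

\begin{Thm}\label{thm:main}
There are constants $c,C>0$ and $t_0$ such that the following holds for every integer $t\ge t_0$.
\begin{enumerate}
\item The curves of geometric genus less than $c\,t^2$ in $\At$ are contained in a proper Zariski closed subset $Y_t\subset\At$.
\item A general point of $\At$ lies on a curve of genus at most $C\,t^2$.
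\end{enumerate}
In particular $c\,t^2\le\covgen(\At)\le C\,t^2$.
\end{Thm}
\begin{proof}
By Proposition~\ref{prop:para} we have $h=0$ and $ct^2\le v\le Ct^2$. So (1) follows from Theorem~\ref{thm:general}.

For (2) we use Zarhin's trick. It equips $(A\times\hat A)^4$ with a principal polarization and so maps $\At$ to the moduli space of principally polarized abelian varieties of dimension $16$. The map extends to the Satake compactifications \cite{KK}, and it pulls the Hodge class back to $8L$. Hence there is a $k$, independent of $t$, such that $kL$ is Cartier and globally generated on $\At^*$. By Bertini's theorem two general members of $|kL|$ meet in a smooth irreducible curve which avoids the boundary and the singular locus. These curves cover a dense open set. On the smooth part of $\At$ the canonical class is $3L$ minus an effective $\bbQ$--divisor supported on the branch locus. So the adjunction formula gives $2g-2\le(3+2k)k^2v\le Ct^2$.
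\end{proof}

In terms of families of abelian surfaces the theorem reads as follows.

\begin{Cor}
Let $t\ge t_0$. If a non--isotrivial family of $(1,t)$--polarized abelian surfaces over an open subset of a curve of genus $g$ has a member whose moduli point lies outside $Y_t$, then $t\le C\sqrt g$. The exponent $\frac12$ cannot be lowered, for any choice of the proper closed subsets $Y_t$.
\end{Cor}
\begin{proof}
The base dominates a curve in $\At$ which is not contained in $Y_t$, so $g\ge ct^2$. Conversely, let $V$ be one of the curves constructed in the proof of Theorem~\ref{thm:main}(2). A general point of $V$ has automorphism group $\{\pm1\}$. The obstruction to a family over the function field of $V$ lies in its Brauer group, which vanishes by Tsen's theorem.
\end{proof}

The constant in Theorem~\ref{thm:degree} could in principle be computed, and that theorem holds for every $t$. The threshold $t_0$, however, comes from \cite{ABB} and is not effective. Nor does the proof identify $Y_t$. One would expect that it can be taken to be a union of Humbert surfaces.

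We have not obtained a bound of order $t^2$ for the covering gonality or the degree of irrationality of $\At$ (see \cite{ABL} for upper bounds on the latter). Our method would need an analogue of Theorem~\ref{thm:dbar} for $(3,1)$--forms. There the lowest eigenvalue of the curvature enters alone, and the argument of Section~\ref{sec:weight} does not control it.

\begin{thebibliography}{99}

\bibitem{ABB} M.~Abert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault, I.~Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. 185 (2017), 711--790.

\bibitem{Abr} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices 1996, 1005--1011.

\bibitem{ABL} D.~Agostini, I.~Barros, K.-W.~Lai, \emph{On the irrationality of moduli spaces of projective hyperk\"ahler manifolds}, arXiv:2307.07391.

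\bibitem{AN} A.~Andreotti, F.~Norguet, \emph{La convexit\'e holomorphe dans l'espace analytique des cycles d'une vari\'et\'e alg\'ebrique}, Ann. Scuola Norm. Sup. Pisa 21 (1967), 31--82.

\bibitem{Ber} B.~Berndtsson, \emph{An introduction to things $\db$}, in: Analytic and Algebraic Geometry, IAS/Park City Math. Ser. 17, Amer. Math. Soc., 2010, 7--76.

\bibitem{BFJ} S.~Boucksom, C.~Favre, M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009), 279--308.

\bibitem{Bru} Y.~Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, arXiv:2007.12965.

\bibitem{CGT} J.~Cheeger, M.~Gromov, M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

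\bibitem{CHH} M.~Cowling, U.~Haagerup, R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988), 97--110.

\bibitem{Dem82} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.

\bibitem{Dem93} J.-P.~Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993), 323--374.

\bibitem{EZ} M.~Eichler, D.~Zagier, \emph{The Theory of Jacobi Forms}, Progr. Math. 55, Birkh\"auser, 1985.

\bibitem{Erd} C.~Erdenberger, \emph{The Kodaira dimension of certain moduli spaces of abelian surfaces}, arXiv:math/0305225.

\bibitem{Far} G.~Farkas, \emph{The covering genus of the moduli space of curves}, arXiv:2612.11623.

\bibitem{FL} M.~Fr\c{a}czyk, B.~Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2412.01510 and arXiv:2609.40200.

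\bibitem{GR} H.~Grauert, R.~Remmert, \emph{Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956), 175--194.

\bibitem{Gri} V.~Gritsenko, \emph{Irrationality of the moduli spaces of polarized abelian surfaces}, Internat. Math. Res. Notices 1994, 235--243.

\bibitem{GP} M.~Gross, S.~Popescu, \emph{Calabi--Yau threefolds and moduli of abelian surfaces I}, Compositio Math. 127 (2001), 169--228.

\bibitem{Hor} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{HT} J.-M.~Hwang, W.-K.~To, \emph{Uniform boundedness of level structures on abelian varieties over complex function fields}, Math. Ann. 335 (2006), 363--377.

\bibitem{KK} P.~Kiernan, S.~Kobayashi, \emph{Satake compactification and extension of holomorphic mappings}, Invent. Math. 16 (1972), 237--248.

\bibitem{Kli} H.~Klingen, \emph{Introductory Lectures on Siegel Modular Forms}, Cambridge Univ. Press, 1990.

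\bibitem{LY} P.~Li, S.-T.~Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.

\bibitem{Mum} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977), 239--272.

\bibitem{Nad} A.~M.~Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. 129 (1989), 161--178.

\bibitem{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002), 133--192.

\bibitem{RS} B.~Roberts, R.~Schmidt, \emph{Local Newforms for $\mathrm{GSp}(4)$}, Lecture Notes in Math. 1918, Springer, 2007.

\bibitem{San} G.~K.~Sankaran, \emph{Moduli of polarised abelian surfaces}, Math. Nachr. 188 (1997), 321--340.

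\bibitem{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

\end{thebibliography}

\end{document}
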